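\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\stabirr}{stab.irr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\OO}{\mathscr O}
\newcommand{\dd}{\mathrm d}
\newcommand{\Car}{\mathrm C}
\newcommand{\mm}{\mathfrak m}

\title[Degrees of irrationality of Fano hypersurfaces]
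{Residue forms and degrees of irrationality\\ of Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a very general complex hypersurface of degree~$d$ and
dimension $n\geq4$ has degree of irrationality at least
$d-\lceil\log_2 n\rceil-4$, the upper bound being $d-1$.
We show that its stable degree of irrationality is also asymptotic to~$d$
when $d$ is large compared with $\log n$.
In particular, stable degrees of irrationality of Fano varieties are unbounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Once a variety is known to be irrational, one would like to measure by how much.
The \emph{degree of irrationality} $\irr(X)$ of a complex variety~$X$
of dimension~$n$ is the least degree of a dominant rational map
$X\dashrightarrow\PP^n$. Its stable version, introduced in~\cite{Bas}, is
\[ \stabirr(X)=\min_{s\geq0}\irr(X\times\PP^s). \]
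These integers are equal to~$1$ exactly when $X$ is rational,
resp.\ stably rational. We refer to~\cite{CM} for a survey.

Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d\geq2$.
Projection from a point of~$X$ gives
\[ \stabirr(X)\leq\irr(X)\leq d-1. \]
One has $\irr(X)=d-1$ if $d\geq2n+1$, by Bastianelli, De~Poi, Ein, Lazarsfeld
and Ullery~\cite{BDELU}, and $\stabirr(X)=d-1$ if $d\geq 2n+2$,
by Yang~\cite{Yang}. The proofs use the positivity of the canonical bundle.
For Fano and Calabi--Yau hypersurfaces, that is, for $d\leq n+2$,
even the order of magnitude of these invariants was unknown.

In this paper, we determine both of them asymptotically, whenever $d$ is large
compared with~$\log n$. In theorem~\ref{theo.ruled}, we prove that for $n\geq4$,
\[ d-\lceil\log_2 n\rceil-4\leq\irr(X)\leq d-1. \]
The lower bound holds more generally for the degree of every generically finite
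dominant rational map from~$X$ to a ruled variety.
In theorem~\ref{theo.stable}, we prove that for $n\geq9$,
\[ \stabirr(X)\geq p-1\qquad
   \text{for every prime }p\leq d-2\lceil\log_2(n+2)\rceil-2. \]
Consequently, $\irr(X)/d$ and $\stabirr(X)/d$ both tend to~$1$ when $d/\log n$
tends to infinity (corollary~\ref{coro.asymptotic}).

The first unbounded estimate in the Fano range is due to Chen and
Stapleton~\cite{CS}. Building on Koll\'ar's degeneration to inseparable cyclic
covers~\cite{Kol95}, they proved that $\irr(X)\geq\sqrt n/4$ when $n+2-d$ is
fixed and $n$ is large. They also raised the possibility of a linear bound,
which theorem~\ref{theo.ruled} provides with the optimal slope.
Fiammengo~\cite{Fia} recently refined their estimate to
\[ \irr(X)\geq\max_{p\leq d\text{ prime}}
   \min\bigl(p,\,(p+1)\lfloor d/p\rfloor-n\bigr). \]
For $d\leq n+2$, the right hand side is at most $\sqrt d+2$,
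and it gives no information when $d\leq 2n/3$.
As for the stable invariant, Yang~\cite{Yang} asked for its value in the range
$2\lceil(n+2)/3\rceil\leq d\leq 2n$.
After the work of Totaro~\cite{Tot}, Schreieder~\cite{Sch}, Hotchkiss~\cite{Hot},
and B\"ohning, von Bothmer, Pirutka and Zhang~\cite{BBPZ}, one knows that
$\stabirr(X)\geq2$ for $d\geq4$. We are not aware of a better bound
in the literature on Fano hypersurfaces.
To give an example, for $n=1024$ and $d=1025$, the bound of~\cite{Fia} is
$\irr(X)\geq31$, while we obtain $\irr(X)\geq1011$ and $\stabirr(X)\geq996$.

As in~\cite{Kol95,CS,Fia}, we specialize~$X$ to a variety of characteristic~$p$
that carries differential forms. The special fiber is different.
In section~\ref{sec.construction}, we consider hypersurfaces
\[ F(x_1,\dots,x_N,y_1^p,\dots,y_r^p)=0,\qquad N+r=n+1, \]
where $N$ has the order of~$\log n$. Such a hypersurface is the Frobenius
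pullback of a family of hypersurfaces of degree~$d$ in~$\PP^N$.
The relative canonical forms
\[ P\cdot\frac{\dd x_1\wedge\dots\wedge\dd x_{N-1}}{\partial F/\partial x_N},
   \qquad \deg(P)\leq d-N-1, \]
then define absolute differential forms. Their positivity is $d-N-1$,
instead of $d-n-2$ for canonical forms.
The idea of degenerating to a hypersurface fibered over a projective space of
logarithmic dimension comes from~\cite{Sch}, where the obstruction is
an unramified cohomology class.

These hypersurfaces are very singular, and we do not resolve them.
In sections~\ref{sec.forms} and~\ref{sec.regularity}, we use the Cartier operator
to prove that the above forms have no pole along any divisorial valuation,
provided that certain jets of~$F$ avoid a cone whose codimension
is exponential in~$N$. This condition is a variant of Fedder's criterion for
$F$-purity~\cite{Fed}. The Cartier operator was used to extend forms across
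singularities by Kawakami~\cite{Kaw}.

In section~\ref{sec.gonality}, we deduce a lower bound for the gonality of curves
through the generic point. It applies to inseparable maps as well,
which allows us to take $p=2$; in~\cite{CS,Fia}, the bounds
are limited by the characteristic.
We return to characteristic zero in section~\ref{sec.specialization}.
For the stable invariant, we use a chain of rational curves in a Chow variety,
in the spirit of the specialization of $R$-equivalence~\cite{Kol04}.

We do not determine the exact value of $\irr(X)$, and our method gives
nothing when $d\leq\log_2n+5$; see remark~\ref{rema.limits}.

\section{Differential forms in positive characteristic}\label{sec.forms}

\subsection{Regular forms}
In sections~\ref{sec.forms} to~\ref{sec.gonality}, $k$ is an algebraically
closed field of characteristic $p>0$. A \emph{function field} is a finitely
generated extension~$L$ of~$k$, and we write
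$\Omega^q_L=\bigwedge^q\Omega_{L/k}$.

A \emph{divisorial valuation ring} of~$L$ is the local ring~$\OO$, at a point of
codimension one, of a normal $k$-variety with function field~$L$.
Since $k$ is perfect, $\OO$ is a local ring of a smooth variety, so that
$\Omega^q_\OO=\bigwedge^q\Omega_{\OO/k}$ is a free $\OO$-submodule of~$\Omega^q_L$.
Its elements are said to be \emph{regular} at~$\OO$.
The local rings at the closed points of a regular curve over a function field
are divisorial valuation rings.

\subsection{The Cartier operator}
On a smooth $k$-variety, the rule
\[ a\,\dd b_1\wedge\dots\wedge\dd b_q\mapsto
   a^p(b_1\cdots b_q)^{p-1}\,\dd b_1\wedge\dots\wedge\dd b_q \]
defines an isomorphism from the sheaf of $q$-forms to the sheaf of closed
$q$-forms modulo exact ones; see \cite[\S9]{EV}.
Its inverse is the Cartier operator~$\Car$.
It is additive, satisfies $\Car(a^p\theta)=a\,\Car(\theta)$, commutes with
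pullbacks, and maps regular closed forms to regular forms.
The isomorphism extends to forms with logarithmic poles along a smooth divisor
$\{f=0\}$, the form $\dd f/f$ being fixed (\emph{loc.\ cit.}).
In particular, $\Car$ commutes with the residue along this divisor.

\subsection{Residue forms}\label{ss.residue}
Let $N\geq2$, let $L$ be a function field, and let
$f\in L^p[U_1,\dots,U_N]$ be a polynomial whose coefficients are $p$th powers.
We write $f_j=\partial f/\partial U_j$.
Let $x\in L^N$ be such that $f(x)=0$ and $f_N(x)\neq0$. We set
\[ \omega_f=\frac{\dd x_1\wedge\dots\wedge\dd x_{N-1}}{f_N(x)}\in\Omega^{N-1}_L. \]
The coefficients of~$f$ have zero differential, hence $\sum_j f_j(x)\,\dd x_j=0$.
It follows that for every~$j$,
\begin{equation}\label{eq.symmetry}
 f_j(x)\,\omega_f=(-1)^{N-j}\,
 \dd x_1\wedge\dots\wedge\widehat{\dd x_j}\wedge\dots\wedge\dd x_N .
\end{equation}

Let $\mathbf 1=(1,\dots,1)$. For $h=\sum_\alpha c_\alpha^p\,U^\alpha$ in $L^p[U]$,
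we define
\[ T(h)=\sum_\beta c_{p\beta+(p-1)\mathbf 1}\,U^\beta\in L[U]. \]
For plane curves, the next formula is that of St\"ohr and Voloch~\cite{SV}.

\begin{lemm}\label{lemm.cartier}
For every $g\in L^p[U]$, the form $g(x)\omega_f$ is closed, and
\[ \Car\bigl(g(x)\omega_f\bigr)=T(gf^{p-1})(x)\cdot\omega_f. \]
\end{lemm}

\begin{proof}
Since $\Car$ commutes with pullbacks, it suffices to treat the universal case.
Thus we take $f=\sum a_\alpha^pU^\alpha$ and $g=\sum b_\alpha^pU^\alpha$,
where the $a_\alpha$ and $b_\alpha$ are finitely many indeterminates,
and we work on the open subset $\{f_N\neq0\}$ of $\Spec k[a,b,U]$.
On this open subset, $D=\{f=0\}$ is a smooth divisor.

Let $\dd U=\dd U_1\wedge\dots\wedge\dd U_N$ and
$\omega=\dd U_1\wedge\dots\wedge\dd U_{N-1}/f_N$.
Since $\dd f=\sum_j f_j\,\dd U_j$, one has $\dd U=\omega\wedge\dd f$.
The form
\[ \Theta=g\,\frac{\dd U}{f}=g\,\omega\wedge\frac{\dd f}{f} \]
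is closed and has a logarithmic pole along~$D$.
Its residue $g\omega|_D$ is therefore closed.
The form $U^\alpha\dd U$ is exact unless $\alpha=p\beta+(p-1)\mathbf 1$ for
some~$\beta$, in which case its image by~$\Car$ is $U^\beta\dd U$. Hence
\[ \Car(\Theta)=\frac1f\,\Car(gf^{p-1}\,\dd U)
   =T(gf^{p-1})\,\omega\wedge\frac{\dd f}{f}. \]
We conclude by taking residues along~$D$.
\end{proof}

\section{A criterion for regularity}\label{sec.regularity}

\subsection{Jets}\label{ss.jets}
Let
\[ \Lambda=k[u_1,\dots,u_N]/(u_1^p,\dots,u_N^p). \]
The derivations $\partial_j=\partial/\partial u_j$ act on~$\Lambda$.
For an extension~$\kappa$ of~$k$, we write $\Lambda_\kappa=\Lambda\otimes_k\kappa$.

Let $\OO$ be a divisorial valuation ring of~$L$, with maximal ideal~$\mm$
and residue field~$\kappa$; reduction modulo~$\mm$ is denoted by a bar.
We keep the notation of~\S\ref{ss.residue}, and we assume that $x\in\OO^N$
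and $f\in\OO^p[U]$. For $g\in\OO^p[U]$, let
\[ J(g)=\bar g(\bar x+u)\in\Lambda_\kappa. \]

\begin{lemm}\label{lemm.pole}
Assume that $\omega_f$ is not regular at~$\OO$. Then:
\begin{enumerate}
\item one has $f_j(x)\in\mm$ for every~$j$;
\item one has $J(g)J(f)^{p-1}=0$ for every $g\in\OO^p[U]$ such that $g(x)\in\mm$.
\end{enumerate}
\end{lemm}

\begin{proof}
The first assertion follows from~\eqref{eq.symmetry}.

Let $g\in\OO^p[U]$ be such that $g(x)\in\mm$, let $h=gf^{p-1}$, and assume that
$J(h)\neq0$. The monomials $U^\alpha$, with $0\leq\alpha_i\leq p-1$,
form a basis of
\[ \kappa[U]/(U_1^p-\bar x_1^p,\dots,U_N^p-\bar x_N^p)\simeq\Lambda_\kappa. \]
The coordinate of~$\bar h$ on~$U^\alpha$ is the reduction of
$T(U^{(p-1)\mathbf 1-\alpha}h)(x)^p$. After multiplying~$g$ by a monomial,
we may thus assume that $\varepsilon=T(h)(x)$ is a unit of~$\OO$.

Let $\pi$ be a uniformizer, and let $\nu\geq1$ be the least integer such that
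$\pi^\nu\omega_f$ is regular. Since $g(x)\in\mm$ and $p(\nu-1)+1\geq\nu$,
the closed form $\pi^{p(\nu-1)}g(x)\omega_f$ is regular.
So is its image by~$\Car$, which is $\pi^{\nu-1}\varepsilon\,\omega_f$
by lemma~\ref{lemm.cartier}. This contradicts the definition of~$\nu$.
\end{proof}

\subsection{Degenerate jets}\label{ss.sigma}
From now on, we assume that $N\geq3$, and that $N$ is odd if $p$ is odd.
We view $\Lambda$ as an affine space over~$k$, and we define a closed cone
$\Sigma\subset\Lambda$ and an integer $\gamma(p,N)$ as follows.

If $p$ is odd, $\Sigma$ is the set of all~$\phi$ such that
$\phi^{p-1}\partial_j\phi=0$ for every~$j$, and
\[ \gamma(p,N)=2^{(N-1)/2}. \]

If $p=2$, $\Sigma$ is the closure of the set of all products
\[ (u_i-\psi)(u_j-\psi')\,\chi, \]
where $i\neq j$, the elements $\psi,\psi',\chi$ belong to the subalgebra
generated by the $N-2$ other variables, and $\psi(0)=\psi'(0)=0$. We set
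\[ \gamma(2,N)=2^{N-2}+2. \]

\begin{lemm}\label{lemm.codim}
Let $V$ be a vector subspace of~$\Lambda$ that contains the classes of all
polynomials of degree at most~$N$. Then $\Sigma\cap V$ has codimension
at least $\gamma(p,N)$ in~$V$.
\end{lemm}

\begin{proof}
If $p=2$, then $V=\Lambda$ has dimension~$2^N$, and counting parameters
gives $\dim\Sigma\leq3\cdot2^{N-2}-2$.

Assume that $p$ is odd and write $N=2s+1$.
To a polynomial~$\psi$ in $s$~variables, of degree at most one in each of them,
we associate
\[ \phi=u_N\,\psi(u_1,\dots,u_s)+\psi(u_{s+1},\dots,u_{2s})\in V. \]
Modulo~$u_N$, the product $\phi^{p-1}\partial_N\phi$ is equal to
$\psi(u_1,\dots,u_s)\,\psi(u_{s+1},\dots,u_{2s})^{p-1}$.
This polynomial has degree at most $p-1$ in each variable,
hence is nonzero in~$\Lambda$ if $\psi\neq0$.
We have found a subspace of~$V$, of dimension~$2^s$, that meets the closed cone
$\Sigma\cap V$ only at the origin. This implies the assertion.
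\end{proof}

\begin{prop}\label{prop.regular}
With the notation of~\S\ref{ss.jets}, if $J(f)\notin\Sigma(\kappa)$,
then $\omega_f$ is regular at~$\OO$.
\end{prop}

\begin{proof}
Assume that $\omega_f$ is not regular, and let $\phi=J(f)$.
If $p$ is odd, lemma~\ref{lemm.pole} applied to $g=f_j$
shows that $\phi\in\Sigma(\kappa)$.

Let $p=2$. The conclusions of lemma~\ref{lemm.pole} are symmetric in the variables.
After renumbering them, we may assume that $\bar x_1,\dots,\bar x_\rho$
is a $2$-basis of $\kappa^2(\bar x_1,\dots,\bar x_N)$ over~$\kappa^2$.
There are two cases.

\emph{Assume that $\rho\leq N-2$.}
For $j\in\{N-1,N\}$, the element $\bar x_j$ is a polynomial in
$\bar x_1,\dots,\bar x_\rho$ with coefficients in~$\kappa^2$.
Lifting these coefficients, we get $g_j\in\OO^2[U_1,\dots,U_\rho]$ such that
$x_j-g_j(x)\in\mm$. Let $v_j=J(U_j-g_j)$.
One has $v_j=u_j-\psi_j$, where $\psi_j(0)=0$ and $\psi_j$ belongs to
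the subalgebra~$\Lambda'$ of~$\Lambda_\kappa$ generated by $u_1,\dots,u_{N-2}$.
In particular, $v_j^2=0$, and $1,v_{N-1},v_N,v_{N-1}v_N$ is a basis
of~$\Lambda_\kappa$ over~$\Lambda'$.
By lemma~\ref{lemm.pole}, one has $v_{N-1}\phi=v_N\phi=0$.
Hence $\phi\in v_{N-1}v_N\Lambda'$, and $\phi\in\Sigma(\kappa)$.

\emph{Assume that $\rho\geq N-1$.}
Modulo the polynomials $U_i^2-\bar x_i^2$, write $\bar f=A+A'U_N$,
where $A,A'\in\kappa^2[U_1,\dots,U_{N-1}]$ have degree at most one in each variable.
By lemma~\ref{lemm.pole}, one has $A'(\bar x)=\bar f_N(\bar x)=0$,
and then $A(\bar x)=\bar f(\bar x)=0$.
Since $\bar x_1,\dots,\bar x_{N-1}$ are $2$-independent, we get $A=A'=0$.
Hence $\phi=0$, which belongs to~$\Sigma(\kappa)$.
\end{proof}

\section{Hypersurfaces with many differential forms}\label{sec.construction}

\begin{defi}\label{defi.positive}
Let $Y\subset\PP^{n+1}_k$ be an integral hypersurface, distinct from the
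hyperplane at infinity. Let $K=k(Y)$, and let $z_1,\dots,z_{n+1}\in K$
be the affine coordinates.
A form $\omega\in\Omega^q_K$ is \emph{$e$-positive} if the following holds:
for every polynomial~$P$ of degree at most~$e$ and every function field
$L\supset K$, the image of $P(z)\omega$ in~$\Omega^q_L$ is regular
at all divisorial valuation rings of~$L$.
\end{defi}

\subsection{A linear system}\label{ss.system}
Let $N$ be as in~\S\ref{ss.sigma}, and assume that
\begin{equation}\label{eq.range}
 N\leq n\qquad\text{and}\qquad n+1<\gamma(p,N).
\end{equation}
Let $m=p\mu$ be a positive multiple of~$p$, and let $d$ be equal to $m+N$ or
to $m+N+1$. We set
\[ r=n+1-N\geq1,\qquad e=d-N-1\leq m. \]
We use homogeneous coordinates $(x_0:\dots:x_N:y_1:\dots:y_r)$ on~$\PP^{n+1}_k$,
the hyperplane at infinity being $\{x_0=0\}$.
Let $\mathscr F$ be the vector space of all forms
\[ F=\sum_{|\nu|\leq\mu}y^{p\nu}F_\nu(x_0,\dots,x_N), \]
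where $\nu\in\mathbf N^r$ and $F_\nu$ is homogeneous of degree $d-p|\nu|$.
These degrees are all at least~$N$.

For $0\leq i\leq N$, let $F_{\nu,i}(U_1,\dots,U_N)$ be the polynomial obtained
from~$F_\nu$ by setting $x_i=1$.
For $w=(w_0,\dots,w_r)$, with coordinates in a $k$-algebra, let
\[ F_{i,w}(U)=\sum_{|\nu|\leq\mu}
   \bigl(w_0^{\mu-|\nu|}w_1^{\nu_1}\cdots w_r^{\nu_r}\bigr)^p\,F_{\nu,i}(U). \]

\begin{lemm}\label{lemm.general}
A general $F\in\mathscr F$ has the following properties.
\begin{enumerate}
\item It is irreducible, and $\partial F/\partial x_j\neq0$ for $0\leq j\leq N$.
\item For every~$i$, every extension~$\kappa$ of~$k$, every $a\in\kappa^N$
and every nonzero $w\in\kappa^{r+1}$, the class of $F_{i,w}(a+u)$
in~$\Lambda_\kappa$ does not belong to~$\Sigma(\kappa)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The conditions in~(1) are open.
The form $y_1^mx_2^{d-m}+x_1^d+x_1x_0^{d-1}$ is irreducible by Eisenstein's
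criterion, and $\mathscr F$ contains the monomials $x_jx_i^{d-1}$, for $i\neq j$.
This proves~(1).

Fix~$i$. Since $\Sigma$ is a closed cone, the condition $F_{i,w}(a+u)\in\Sigma$
defines a closed subset~$I$ of $\mathscr F\times\Aff^N\times\PP^r$.
For a given $k$-point $(a,w)$, the map $F\mapsto F_{i,w}(a+u)$ is linear.
At least one of the monomials $w_0^{\mu-|\nu|}w_1^{\nu_1}\cdots w_r^{\nu_r}$ is
nonzero, so that the image of this map contains all polynomials of degree
at most~$N$. By lemma~\ref{lemm.codim}, the fiber of~$I$ over $(a,w)$
has codimension at least $\gamma(p,N)$ in~$\mathscr F$.
Since $\gamma(p,N)>n+1=N+r$, the image of~$I$ in~$\mathscr F$ is not dense.
For $F$ outside this image, the fiber of~$I$ over~$F$ is empty, which proves~(2).
\end{proof}

\begin{theo}\label{theo.forms}
Let $Y\subset\PP^{n+1}_k$ be the hypersurface of degree~$d$ defined by
a general $F\in\mathscr F$. Then $Y$ is integral and carries a nonzero
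$(d-N-1)$-positive form of degree $N-1$.
\end{theo}

\begin{proof}
Let $K=k(Y)$. The derivatives $\partial F/\partial x_j$ do not vanish
identically on~$Y$, because they are nonzero and have degree~$d-1$.
In the chart $x_0=1$, the functions $x_1,\dots,x_{N-1},y_1,\dots,y_r$
thus form a separating transcendence basis of~$K$, and
\[ \omega=\frac{\dd x_1\wedge\dots\wedge\dd x_{N-1}}{\partial F/\partial x_N} \]
is a nonzero element of~$\Omega^{N-1}_K$.
It is the form of~\S\ref{ss.residue} attached to the polynomial
$F(1,U,y)\in K^p[U]$. By~\eqref{eq.symmetry}, it does not depend, up to sign,
on the numbering of $x_1,\dots,x_N$.

Let $\omega^{(i)}$ be the form defined in the same way in the chart $x_i=1$.
We claim that
\begin{equation}\label{eq.charts}
 \omega^{(i)}=\pm(x_i/x_0)^{e}\,\omega .
\end{equation}
It suffices to treat $i=1$. Setting $x_0=1$, the coordinates of the new chart are
$x'_0=1/x_1$, $x'_j=x_j/x_1$ and $y'=y/x_1$. One has
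\[ \dd x'_0\wedge\dd x'_2\wedge\dots\wedge\dd x'_{N-1}
   =-x_1^{-N}\,\dd x_1\wedge\dots\wedge\dd x_{N-1}, \]
while the derivative $\partial F/\partial x_N$, being homogeneous of degree $d-1$,
is multiplied by~$x_1^{1-d}$. Since $e=d-1-N$, this gives~\eqref{eq.charts}.

Let $P$ be a polynomial of degree at most~$e$, and let $\OO$ be a divisorial
valuation ring of a function field $L\supset K$.
Choose $i$ such that $x_j/x_i\in\OO$ for $0\leq j\leq N$.
By~\eqref{eq.charts}, one has $P\omega=\pm P'\omega^{(i)}$, where $P'$
is a polynomial of degree at most~$e$ in the coordinates of the chart $x_i=1$.
We denote these coordinates by $x\in\OO^N$ and $y\in L^r$.

Choose $w_0\in\{1,1/y_1,\dots,1/y_r\}$ such that
\[ w=(w_0,w_0y_1,\dots,w_0y_r) \]
belongs to~$\OO^{r+1}$; one of its coordinates is then equal to~$1$.
The polynomial $f=F_{i,w}$ belongs to~$\OO^p[U]$, and it is equal to
$w_0^m\sum_\nu y^{p\nu}F_{\nu,i}(U)$.
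Therefore, $f(x)=0$ and $\omega_f=\pm w_0^{-m}\omega^{(i)}$.
By lemma~\ref{lemm.general} and proposition~\ref{prop.regular},
the form $\omega_f$ is regular at~$\OO$.
Finally, $w_0^mP'(x,y)\in\OO$, because $\deg(P')\leq e\leq m$. Hence
\[ P\omega=\pm w_0^mP'(x,y)\,\omega_f \]
is regular at~$\OO$.
\end{proof}

\section{Gonality}\label{sec.gonality}

For separable maps, the argument below is the usual one with traces of forms
\cite{BDELU,CS}. In general, we first complete the given form to a form of
top degree, for which there is a nonzero trace even in the inseparable case.

\begin{prop}\label{prop.gonality}
Let $Y$ and $K$ be as in definition~\ref{defi.positive}, and let
$\omega\in\Omega^q_K$ be $e$-positive.
Let $L\supset K$ be a function field such that the image of~$\omega$
in~$\Omega^q_L$ is nonzero. Let $\kappa$ be a subfield of~$L$ containing~$k$,
and let $t\in L$ be transcendental over~$\kappa$.
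Assume that $\delta=[L:\kappa(t)]$ is finite and that $K$ is not algebraic
over~$\kappa$. Then
\[ \delta\geq e-1. \]
\end{prop}

\begin{proof}
We first reduce to the case where $L$ is equal to the compositum $L'=\kappa K$.
Both $L$ and~$L'$ have transcendence degree one over~$\kappa$.
At least one coefficient~$t'$ of the characteristic polynomial of~$t$ over~$L'$
is transcendental over~$\kappa$.
Its polar divisor is bounded by the pushforward of the polar divisor of~$t$,
so that $[L':\kappa(t')]\leq\delta$.
We may thus replace $(L,t)$ by $(L',t')$ and assume that
$L=\kappa(z_1,\dots,z_{n+1})$.

Let $D$ be the transcendence degree of~$L$ over~$k$, and let $C$ be the regular
projective curve over~$\kappa$ with function field~$L$.
The morphism $C\to\PP^1_\kappa$ defined by~$t$ spreads out to a finite surjective
morphism $\pi\colon\mathscr C\to B\times\PP^1$ of smooth $k$-varieties,
with $k(B)=\kappa$. By duality for finite morphisms
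\cite[chap.~III, \S\S6--8]{Har}, one has
\[ \pi_*\Omega^D_{\mathscr C}\simeq
   \mathscr Hom(\pi_*\OO_{\mathscr C},\Omega^D_{B\times\PP^1}), \]
whether $\pi$ is separable or not.
Evaluating at~$1$, we get a nonzero $\kappa(t)$-linear map
$\tau\colon\Omega^D_L\to\Omega^D_{\kappa(t)}$
which takes forms regular on~$C$ to forms regular on~$\PP^1_\kappa$.
The restriction of $\Omega^D_{B\times\PP^1}$ to~$\PP^1_\kappa$ is isomorphic
to~$\OO(-2)$. Consequently,
\begin{equation}\label{eq.trace}
 \tau(\eta)=0\quad\text{for every $\eta\in\Omega^D_L$ which is regular on~$C$.}
\end{equation}

Let $c=\dim_L\Omega_{L/\kappa}$. After renumbering the coordinates,
$\Omega^1_L$ has a basis of the form
\[ \dd b_1,\dots,\dd b_{D-c},\ \dd z_1,\dots,\dd z_c,\qquad b_i\in\kappa. \]
Since $\omega\neq0$ in~$\Omega^q_L$, there is an exterior product~$\theta$ of $D-q$
of these forms such that $\eta=\omega\wedge\theta$ is nonzero.

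Let us show that $P(z)\eta$ is regular on~$C$ when $\deg(P)\leq e-c-1$.
Let $\OO$ be the local ring of a closed point of~$C$.
The forms~$\dd b_i$ are regular at~$\OO$.
If all the~$z_i$ belong to~$\OO$, then $\theta$ and $P(z)\omega$ are regular.
Otherwise, let $z_\ell$ be a coordinate with a pole of maximal order,
and put $s_0=1/z_\ell$ and $s_i=z_i/z_\ell$; these are elements of~$\OO$.
One has $\dd z_i=z_\ell(\dd s_i-z_\ell s_i\,\dd s_0)$.
Since $\dd s_0\wedge\dd s_0=0$, it follows that $z_\ell^{-c-1}\theta$ is regular.
The form $z_\ell^{c+1}P(z)\omega$ is regular as well, because $\omega$
is $e$-positive. Hence so is their exterior product $P(z)\eta$.

For $i\geq0$, let $L_i$ be the $\kappa(t)$-subspace of~$L$ spanned by the
polynomials of degree at most~$i$ in $z_1,\dots,z_{n+1}$.
The union of these subspaces is~$L$, and $L_i=L_{i+1}$ implies $L_i=L$.
The field~$L$ is generated over~$\kappa$ by~$t$ and $\dim(L_1)-1$ other elements,
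so that $\dim(L_1)\geq c$.

If $c\geq e-1$, we get $\delta\geq c\geq e-1$.
Otherwise, let $i=e-c-1\geq1$. By~\eqref{eq.trace}, the nonzero linear map~$\tau$
vanishes on~$L_i\eta$, hence $L_i\neq L$.
The inclusions $L_1\subset L_2\subset\dots\subset L_i\subset L$ are then all strict,
and $\delta\geq c+i=e-1$.
\end{proof}

\section{Specialization}\label{sec.specialization}

\subsection{Lifting to characteristic zero}\label{ss.lift}
We say that a complex hypersurface is \emph{very general} if it has an equation
whose coefficients are algebraically independent over~$\QQ$.
Let $X\subset\PP^{n+1}_\CC$ be such a hypersurface, of degree~$d$.

Let $k=\overline{\FF}_p$, and let $Y\subset\PP^{n+1}_k$ be an integral
hypersurface of degree~$d_0$, with $2\leq d_0\leq d$, defined by a form~$F$.
Every residue class in the ring~$W(k)$ of Witt vectors is uncountable.
We can therefore lift $x_0^{d-d_0}F$ to a form~$\tilde F$ over~$W(k)$
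whose coefficients are algebraically independent over~$\QQ$.
There is an isomorphism from~$\CC$ to an algebraic closure of $W(k)[1/p]$
that takes the equation of~$X$ to~$\tilde F$, and we use it to identify
these two fields.

Any given rational map from~$X$, or from $X\times\PP^s$, is defined over
a finite extension~$E$ of $W(k)[1/p]$.
The ring of integers~$R$ of~$E$ is a discrete valuation ring with residue field~$k$.
Let $\mathscr X\subset\PP^{n+1}_R$ be the hypersurface defined by~$\tilde F$.
Its special fiber has $Y$ as a component of multiplicity one.
The local ring of~$\mathscr X$ at the generic point of~$Y$ is thus
a discrete valuation ring. We denote by~$w$ the corresponding valuation
of~$E(X)$; its residue field is $K=k(Y)$.

\begin{theo}\label{theo.ruled}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree~$d\geq2$,
with $n\geq4$. Every dominant rational map $X\dashrightarrow Z\times\PP^1$,
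where $\dim(Z)=n-1$, has degree at least $d-\lceil\log_2n\rceil-4$.
In particular,
\[ d-\lceil\log_2n\rceil-4\leq\irr(X)\leq d-1. \]
\end{theo}

\begin{proof}
Let $p=2$ and $N=\lceil\log_2n\rceil+2$. Then $N\leq n$ and
$\gamma(2,N)\geq n+2$, so that \eqref{eq.range} holds.
The asserted bound is $d-N-2$, and we may assume that it is at least~$2$.
Let $m$ be the even element of $\{d-N,d-N-1\}$.
By theorem~\ref{theo.forms}, there is an integral hypersurface~$Y$ of degree~$d$
over $k=\overline{\FF}_2$ with a nonzero $(d-N-1)$-positive form.

Let $\delta$ be the degree of the given map. We use the notation
of~\S\ref{ss.lift}. Maps to ruled varieties specialize
\cite[theorem~1.1]{CS}; here is the argument in terms of valuations.
The field~$E(X)$ is an extension of degree~$\delta$ of a field~$M(t)$,
where $M$ has transcendence degree $n-1$ over~$E$.
Let $K'$ and $\kappa_0$ be the residue fields of the restrictions of~$w$
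to~$M(t)$ and to~$M$. One has $[K:K']\leq\delta$, so that $K'$ has
transcendence degree~$n$ over~$k$, while $\kappa_0$ has transcendence degree
at most $n-1$. The ruled residue theorem~\cite{Ohm} asserts that if the residue
field of a valuation of~$M(t)$ is not algebraic over the residue field of~$M$,
then it is a rational function field in one variable over a finite extension
of the latter. Hence $K'=\kappa(t')$, with $t'$ transcendental over~$\kappa$.
Proposition~\ref{prop.gonality}, applied with $L=K$, gives $\delta\geq d-N-2$.
\end{proof}

\subsection{Chow forms}\label{ss.chow}
This argument does not suffice for $X\times\PP^s$, because the curves it
produces may be contracted by the projection to~$Y$.
We will find a suitable curve by following a zero-cycle as it moves.

Let $A/B$ be a finite extension of fields, and let $Q\in\PP^{n+1}(A)$.
The \emph{Chow form} of~$Q$ is the norm
\[ \Ch(Q)=\mathrm N_{A/B}(\lambda_0Q_0+\dots+\lambda_{n+1}Q_{n+1})\in B[\lambda]. \]
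It is well defined up to~$B^\times$. Over an algebraic closure of~$B$, its
irreducible factors are the linear forms attached to the conjugates of~$Q$.

Let $v$ be a discrete valuation of~$B$. For a nonzero polynomial~$\Phi$ over~$B$,
let $v(\Phi)$ be the least valuation of its coefficients.
The \emph{reduction}~$\bar\Phi$ is obtained by rescaling~$\Phi$
so that $v(\Phi)=0$, and reducing its coefficients.
It is nonzero, well defined up to a scalar, and multiplicative in~$\Phi$.
If $A/B$ is separable, then
\begin{equation}\label{eq.chow}
 \overline{\Ch(Q)}=\prod_{u\mid v}\Ch(\bar Q_u)^{e(u/v)}.
\end{equation}
Here $u$ runs over the extensions of~$v$ to~$A$, the integer $e(u/v)$ is the
ramification index, and $\bar Q_u$ is the reduction of~$Q$, a point with values in
the residue field of~$u$. Indeed, the norm is the product of the local norms,
and each of these can be computed after choosing coordinates of~$Q$
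which are integral at~$u$ and not all in the maximal ideal.

\begin{prop}\label{prop.moving}
With the notation of~\S\ref{ss.lift}, assume that
$\stabirr(X)=\delta<p$. Then there exist a function field~$\kappa$ over~$k$,
an extension~$L$ of~$\kappa(t)$ of degree at most~$\delta$,
and a $k$-embedding $K\to L$, such that $K$ is not algebraic over~$\kappa$
and such that $\Omega^q_K\to\Omega^q_L$ is injective for every~$q$.
\end{prop}

\begin{proof}
Choose $s$ and~$E$ such that $A=E(X)(t_1,\dots,t_s)$ is an extension of
degree~$\delta$ of a purely transcendental extension
$B=E(\xi_1,\dots,\xi_{n+s})$.
Extend~$w$ to~$A$ as the Gauss valuation; its residue field is $K(t_1,\dots,t_s)$.
Let $v$ be the restriction of~$w$ to~$B$, and let $\kappa$ be its residue field.
The field $K(t_1,\dots,t_s)$ is a finite extension of~$\kappa$, and we embed it in an
algebraic closure~$\bar\kappa$.

Let $P\in\mathscr X(A)$ be the tautological point.
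Its reduction $\bar P\in Y(K)\subset Y(\bar\kappa)$ is the generic point of~$Y$.
Let $\ell=\sum\lambda_i\bar P_i\in\bar\kappa[\lambda]$.
Clearing denominators, we view $\Ch(P)$ as a polynomial
$\Phi(\xi,\lambda)\in E[\xi,\lambda]$; let $h$ be its degree in~$\xi$.
For a general $\sigma\in E^{n+s}$, one has
\[ \Phi(\xi+t\sigma,\lambda)=\sum_{i=0}^hc_i\,t^i,\qquad c_i\in B[\lambda], \]
where $c_0=\Ch(P)$ and $c_h$ is a nonzero element of~$E[\lambda]$.
By~\eqref{eq.chow}, the linear form~$\ell$ divides~$\bar c_0$.
It does not divide~$\bar c_h$: indeed, $\bar c_h\in k[\lambda]$,
the field~$k$ is algebraically closed, and $\bar P$ is not defined over~$k$.

Consider the Newton polygon of the points $(i,v(c_i))$.
It has an edge, with endpoints of abscissae $i<j$, such that
$\ell$ divides~$\bar c_i$ and does not divide~$\bar c_j$.
Choose a finite totally ramified extension~$B'$ of~$(B,v)$ and an element
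$b\in B'$ whose valuation is the opposite of the slope of this edge.
We endow~$B'(t)$ with the Gauss valuation, whose residue field is~$\kappa(t)$.
Let $\Gamma\in\kappa[t][\lambda]$ be the reduction of
\[ \Phi(\xi+bt\sigma,\lambda)=\sum_{i'=0}^h c_{i'}b^{i'}t^{i'}. \]
Its lowest and highest coefficients in~$t$ are $\bar c_i$ and~$\bar c_j$,
up to scalars. These are also the reductions of~$\Gamma$ at the places $t=0$
and $t=\infty$ of~$\kappa(t)$.

The substitution $\xi\mapsto\xi+bt\sigma$ defines an $E$-embedding $B\to B'(t)$.
Base changing~$P$ along it, we see that $\Phi(\xi+bt\sigma,\lambda)$ is a product
of Chow forms of points of~$\mathscr X$, with values in extensions of~$B'(t)$
whose degrees add up to~$\delta$.
By~\eqref{eq.chow}, $\Gamma$ is a product of Chow forms of points of the special
fiber~$\mathscr X_k$, with values in extensions of~$\kappa(t)$ of degrees
at most~$\delta$.
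Among them, there is a point $Q\in\mathscr X_k(L)$ such that $\ell$ divides
the reduction of~$\Ch(Q)$ at $t=0$, but not its reduction at $t=\infty$.
In particular, $Q$ is not algebraic over~$\kappa$;
otherwise, $\Ch(Q)$ would be proportional to an element of~$\kappa[\lambda]$
and these two reductions would coincide.

Since $[L:\kappa(t)]<p$, the extension $L/\kappa(t)$ is separable and we can
apply~\eqref{eq.chow} at $t=0$.
We get a divisorial valuation ring~$\OO$ of~$L$ above $t=0$, with
residue field~$\kappa'$, and a $\kappa$-embedding $\kappa'\to\bar\kappa$
that takes the reduction of~$Q$ to~$\bar P$.
Since $\bar P$ is the generic point of the reduced component~$Y$ of~$\mathscr X_k$,
the point $Q\in\mathscr X_k(\OO)$ is given by an embedding $K\to\OO\subset L$.
By the previous paragraph, $K$ is not algebraic over~$\kappa$.

It remains to prove the assertion on differential forms.
The compositum $\kappa K\subset\bar\kappa$ is contained in $K(t_1,\dots,t_s)$,
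hence is separable over~$K$. The field~$\kappa'$ contains~$\kappa K$, and
\[ [\kappa':\kappa K]\leq[\kappa':\kappa]\leq\delta<p. \]
Consequently, $\kappa'$ is separable over~$K$, and the composition
\[ \Omega^q_K\to\Omega^q_\OO\to\Omega^q_{\kappa'} \]
is injective. So is the first arrow, and $\Omega^q_\OO\subset\Omega^q_L$.
\end{proof}

\begin{theo}\label{theo.stable}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree~$d$,
with $n\geq9$. For every prime number
$p\leq d-2\lceil\log_2(n+2)\rceil-2$, one has
\[ \stabirr(X)\geq p-1. \]
\end{theo}

\begin{proof}
We may assume that $p$ is odd. Let $N=2\lceil\log_2(n+2)\rceil+1$.
Then $\gamma(p,N)\geq n+2$, and $N\leq n$ because $n\geq9$,
so that \eqref{eq.range} holds.
By theorem~\ref{theo.forms}, applied with $m=p$, there is an integral
hypersurface~$Y$ over~$\overline{\FF}_p$, of degree $d_0=p+N+1\leq d$,
with a nonzero $p$-positive form~$\omega$.

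Let $\delta=\stabirr(X)$; we may assume that $\delta<p$.
The fields $\kappa$ and~$L$ furnished by proposition~\ref{prop.moving} satisfy
the hypotheses of proposition~\ref{prop.gonality}. Hence
$\delta\geq[L:\kappa(t)]\geq p-1$.
\end{proof}

\begin{coro}\label{coro.asymptotic}
There is an absolute constant~$c$ such that every very general hypersurface
$X\subset\PP^{n+1}_\CC$ of degree $d\geq2$ and dimension $n\geq9$ satisfies
\[ d-2\log_2n-c\,d^{0.525}\leq\stabirr(X)\leq\irr(X)\leq d-1. \]
In particular, $\irr(X)\sim\stabirr(X)\sim d$ when $d/\log n\to\infty$,
and the stable degree of irrationality is unbounded on smooth Fano hypersurfaces.
\end{coro}

\begin{proof}
By the theorem of Baker, Harman and Pintz~\cite{BHP}, there is a real
number~$x_0$ such that $[x-x^{0.525},x]$ contains a prime for every $x\geq x_0$.
Let $x=d-2\lceil\log_2(n+2)\rceil-2$, so that $x\geq d-2\log_2n-5$.
If $x\geq x_0$, theorem~\ref{theo.stable} gives
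$\stabirr(X)\geq d-2\log_2n-6-d^{0.525}$.
If $x<x_0$, then $d-2\log_2n<x_0+5$, and the inequality is trivial
for $c$ large enough.
\end{proof}

\begin{rema}\label{rema.limits}
The hypersurface~$Y$ of theorem~\ref{theo.forms} has multiplicity $d-m$ at a
general point of the linear space $\{x_0=\dots=x_N=0\}$.
Projection from such a point has degree $m\leq d-N$.
The logarithmic term in theorem~\ref{theo.ruled} thus cannot be removed
by a finer study of the birational geometry of~$Y$.
It remains open whether $\irr(X)=d-1$ for very general Fano hypersurfaces
of large degree and dimension.
\end{rema}

\end{document}
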